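\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{defi}{Definition}[section]
\newtheorem*{coro}{Corollary}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\p}{\partial}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Breakdown for interface problems]{Small data breakdown for fluid interface problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two drops, mirror images of each other, in a perfect fluid filling $\RR^n$, $n\ge2$, with surface tension and no gravity. Round drops at rest minimize the energy. We prove that arbitrarily small smooth irrotational perturbations of this equilibrium break down in finite time, for all positive densities. Breakdown occurs as soon as the Kelvin impulse toward the mirror plane exceeds a constant multiple of the excess energy $E$. Moreover, every nontrivial small perturbation of bounded frequency breaks down within time $O(E^{-1/2})$ in the future or in the past, and in both if it is released from rest.
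\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the lifespan of solutions to the interface problem for two perfect fluids. The fluids have constant densities $\rho_\pm>0$ and fill regions $\Omega_t^\pm\subset\RR^n$, $n\ge2$, with $\Omega_t^+$ bounded. Away from the interface the velocity and the pressure solve
\begin{equation}\tag{E}
\rho(v_t+\nabla_vv)=-\nabla p,\qquad \nabla\cdot v=0 .
\end{equation}
Let $N$ be the outer unit normal of $\Omega_t^+$ and $\kappa$ the sum of the principal curvatures. The conditions on $\p\Omega_t^+$ are
\begin{equation}\tag{BC}
\begin{cases}
v_+\cdot N=v_-\cdot N=v^\perp,\ \text{the normal speed of the interface},\\
p_+-p_-=\kappa .
\end{cases}
\end{equation}
No gravity or other force acts.

Shatah and Zeng \cite{SZ08} traced the Kelvin--Helmholtz instability to the curvature of the configuration space. They showed that surface tension dominates this curvature, and obtained estimates that are local in time. It is natural to ask whether surface tension keeps solutions smooth for all time. The most favorable case is that of small irrotational data near a minimizer of the energy. We show that the answer is negative even there.

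Our equilibrium is a pair of round drops of unit radius, placed symmetrically about a hyperplane $\Sigma$, and we perturb it within the symmetric class. Equivalently, we consider one drop in a half space with a rigid wall, and then no symmetry is assumed. Let $E$ be the energy above that of the equilibrium, and let $J$ be the Kelvin impulse of one drop toward $\Sigma$. For small $E$ we prove the following.

\smallskip
\noindent 1) \emph{If $J>C_0E$ at some time, the solution breaks down} (Theorem \ref{T:one}). In particular, two round drops that approach head on at a small speed $U$, however small, cannot rebound smoothly. If their centers start a distance $2h$ apart, the lifespan is at most $(1+O(h^{-1/2}+U))\,h/U$.

\smallskip
\noindent 2) \emph{Every nontrivial small perturbation of bounded frequency breaks down within time $O(E^{-1/2})$, in the future or in the past} (Theorem \ref{T:two}). Here bounded frequency means that a fixed higher norm of the data is at most a fixed, arbitrarily large, multiple of $\sqrt E$. Forward breakdown occurs unless the drops initially recede with impulse of order $\sqrt E$. Drops released from rest break down in both directions of time.

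\smallskip
The second statement resembles John's theorem \cite{Jo81} on quasilinear wave equations, in that no special structure of the data is required. At the time of breakdown, a norm of the velocity or of the curvature becomes infinite (see the corollary in Section 4). Our bounds on the lifespan are upper bounds only. We do not describe the singularity, and we do not decide the future of drops that recede with larger impulse.

Local well-posedness of (E), (BC) is due to Ambrose \cite{Am03} and Ambrose and Masmoudi \cite{AM07} for irrotational flow, and to Cheng, Coutand and Shkoller \cite{CCS08} and Shatah and Zeng \cite{SZ11} in general. Near a single circular vortex sheet, Murgante, Roulley and Scrobogna \cite{MRS25} proved almost global existence for almost all Weber numbers below a threshold. Our results show that nothing of this kind holds for two drops. For large data, Hou, Lowengrub and Shelley \cite{HLS97} observed pinching numerically. Ambrose and Siegel \cite{AS26} review the numerical evidence for singularities and compute blow-up in a model equation.

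With only one fluid, the free surface can touch itself while it stays smooth \cite{CCFGG12,CS14}, and a cavity can collapse \cite{LY26}. With two fluids in the plane, such a smooth contact is impossible \cite{FIL16,CS16}, so one cannot obtain breakdown by running a smooth contact backward. The work closest to ours is that of Coutand \cite{Co19}. He proved that a small symmetric drop, heavier than the surrounding fluid and close to the bottom of a symmetric planar container, forms a singularity under gravity. There the weight of the drop drives the motion and the energy confines the drop near the bottom. Neither effect is present here. Collisions of rigid bodies in a perfect fluid are treated in \cite{HM08,MR15}.

Our starting point is the classical fact that the impulse toward a wall increases at a rate proportional to $W=\int_\Sigma|v|^2$; see Benjamin and Ellis \cite{BE66} and Blake \cite{Bl88}. The idea of turning such a wall term into a Riccati inequality is Coutand's. The difficulty is that impulse does not determine velocity, since a deformable body can swim through a perfect fluid \cite{Sa67}. In addition, only the energy is known to stay small. The drop may develop folds, nearly closed cavities and, when $n\ge3$, long thin spikes. Our main estimate says that, despite this, the height $y$ of the centroid obeys
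\[
|J+my'|\le C(E+W^{1/2}),
\]
where $m$ is the virtual mass of a rigid ball. We derive it from the quantitative isoperimetric inequality of Fusco and Julin \cite{FJ14} and from a truncation argument modeled on the Poincar\'e inequality of De Giorgi, Carriero and Leaci \cite{DCL89}. The same estimates allow us to follow one normal mode for a time of order $E^{-1/2}$. Its oscillation keeps $W$ of size $E$ on average and so builds up impulse. This is a form of the attraction between oscillating bodies studied by Bjerknes \cite{Bj06}.

Section 2 computes the evolution of the impulse. Section 3 treats the linearized problem and constructs the test flows. Section 4 states and proves the results.

\medskip
\noindent{\bf Notation.} We write $x=(x',x_n)$, $\RR^n_+=\{x_n>0\}$ and $\Sigma=\{x_n=0\}$. Given a center $z$, we put
\[
r=|x-z|,\quad \nu=\frac{x-z}{r},\quad d=\min(|r-1|,1),\quad B_R=\{r<R\},\quad B=B_1 .
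\]
We identify $\p B$ with the unit sphere $\Sp$, and $\langle\cdot,\cdot\rangle$ is the $L^2(\Sp)$ pairing. The symbol $\CV$ denotes the bounded, Lipschitz, divergence free vector fields on $\RR^n$. The symbol $\CG$ denotes the functions on $\RR^n$ whose gradient is bounded and Lipschitz. The main symbols are listed at the end.

\section{Determining the impulse}

We first fix the class of solutions. The volume of the drops and the coefficient of surface tension are normalized by scaling.

\begin{defi}
A two-drop solution is a solution of (E), (BC) that is invariant under reflection in $\Sigma$ and has the following properties. The region $\Omega_t^+$ consists of a drop $\Omega_t$ and its mirror image, where $\overline\Omega_t\subset\RR^n_+$ is diffeomorphic to a closed ball and $|\Omega_t|=|B|$. The velocity is $v_\pm=\nabla\phi_\pm$, with single valued potentials and $\phi_-\to0$ at infinity. The hypersurface swept out by $S_t=\p\Omega_t$ is $C^2$, and $\phi_\pm$ are $C^2$ in $(t,x)$ up to it.
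\end{defi}

The data are $S_0$ and a function $v^\perp$ of mean zero on $S_0$. Symmetry persists by uniqueness, and the potentials persist by Kelvin's circulation theorem. Thus the Sobolev solutions of \cite{SZ11} with such data, if smooth enough, are two-drop solutions.

From now on we work in $\RR^n_+$ and write $D_t=\RR^n_+\sm\overline\Omega_t$. We have $v_n=0$ on $\Sigma$. Since there is no flux at infinity, $\phi_-=O(|x|^{1-n})$ and $v=O(|x|^{-n})$. The excess energy
\begin{equation}\label{E:energy}
E=\int_{\RR^n_+}\frac{\rho|v|^2}2\,dx+\big(|S_t|-|\Sp|\big)
\end{equation}
is conserved \cite[(3.1)]{SZ08}, and both of its terms are nonnegative.

For $X\in\CV$ of class $C^1$ define
\[
P_X=\int_{S_t}(\rho_+\phi_+-\rho_-\phi_-)\,X\cdot N\,dS .
\]
If $X$ has compact support in $\RR^n_+$, then $P_X=\int\rho v\cdot X\,dx$. To differentiate $P_X$, note that $\int_{S_t}fX\cdot N=\int_{\Omega_t}\nabla f\cdot X$ for any $C^2$ function $f$. Hence
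\[
\frac d{dt}\int_{S_t}fX\cdot N\,dS=\int_{S_t}\big(f_t\,X\cdot N+v^\perp\,\nabla f\cdot X\big)\,dS .
\]
Apply this to extensions of $\phi_\pm$ and use Bernoulli's law $\rho_\pm(\p_t\phi_\pm+\frac12|v_\pm|^2)+p_\pm=c_\pm(t)$. The constants $c_\pm$ drop out because $\int_{S_t}X\cdot N=0$. With $\mathsf T=v\otimes v-\frac12|v|^2I$ we get
\[
P_X'=\int_{S_t}\big(-\kappa X\cdot N+\rho_+X\cdot\mathsf T_+N-\rho_-X\cdot\mathsf T_-N\big)\,dS .
\]
The tensor $\mathsf T$ is divergence free in each fluid, and $\mathsf Te_n=-\frac12|v|^2e_n$ on $\Sigma$. Therefore
\begin{equation}\label{E:PX}
P_X'=\int_{\RR^n_+}\rho\,v\cdot\nabla_vX\,dx-\int_{S_t}\dv_SX\,dS-\frac{\rho_-}2\int_\Sigma|v|^2X_n\,dx' ,
\end{equation}
where $\dv_S$ is the tangential divergence. The impulse toward $\Sigma$ is $J=P_{-e_n}$. By \eqref{E:PX},
\begin{equation}\label{E:J}
J'=\frac{\rho_-}2\,W,\qquad\text{where } W=\int_\Sigma|v|^2\,dx' .
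\end{equation}

\section{Linearization and the test flows}

For a rigid ball, $J$ is a positive multiple of the speed toward $\Sigma$, so \eqref{E:J} prevents the ball from turning back. A drop released from rest has $J=0$, and the impulse must come from its oscillations. In this section we describe these oscillations. The center $z$ has height $z_n=h>1$ throughout.

\subsection{Potential flows near a ball}
Let $q$ be a function of mean zero on $\Sp$. Let $\Phi_+[q]$ be harmonic in $B$, and let $\Phi_-[q]$ be harmonic in $\RR^n_+\sm\overline B$ and vanish at infinity, with
\[
\p_\nu\Phi_\pm[q]=q\ \text{ on }\p B,\qquad \p_n\Phi_-[q]=0\ \text{ on }\Sigma .
\]
For $k\in C_c^\infty(\Sigma)$ of mean zero, let $\Phi^k$ be harmonic in $\RR^n_+\sm\overline B$ and vanish at infinity, with
\[
\p_\nu\Phi^k=0\ \text{ on }\p B,\qquad \p_n\Phi^k(x',0)=k(x'-z') .
\]

\begin{lemma}\label{L:dense}
For each $h>1$, the traces $\Phi^k|_{\p B}$ are dense in $H^{1/2}(\Sp)$ modulo constants.
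\end{lemma}

\begin{proof}
Suppose that $q\in H^{-1/2}(\Sp)$ has mean zero and annihilates all these traces. By Green's identity, $\Phi_-[q]|_\Sigma$ is orthogonal to every test function of mean zero, so it is constant. Its normal derivative on $\Sigma$ also vanishes. Hence $\Phi_-[q]$ is constant and $q=0$.
\end{proof}

\noindent{\bf Extending the potentials.} The actual interface will cross $\p B$, so we need these flows on both sides of the sphere. Let $(\Phi,Y)\in\CG\times\CV$. We call it an \emph{interior pair} if $Y=\nabla\Phi$ on $\overline B$. We call it an \emph{exterior pair} if $Y=\nabla\Phi$ on $\Sigma\cup\p B\cup(\RR^n_+\sm B)$ and $|\Phi|+|x||\nabla\Phi|=O(|x|^{1-n})$ at infinity in $\RR^n_+$. In both cases $|Y-\nabla\Phi|\le Cd$.

For smooth $q$, the potential $\Phi_+[q]$ extends to an interior pair, and $\Phi_-[q]$ and $\Phi^k$ extend to exterior pairs. Indeed, extend the potential smoothly across the sphere, cutting it off inside $B_2$ in the interior case. The Laplacian of the extension lives in $B$ or in $B_2\sm B$, vanishes to infinite order at the boundary of that set, and has mean zero. Bogovskii's operator \cite[Section III.3]{Ga11} writes it as the divergence of a field in $H^s_0$ of that set, with $s$ as large as we wish. Subtracting this field from $\nabla\Phi$ gives $Y$. In the exterior case we continue $\Phi$ below $\Sigma$ by a $C^{1,1}$ reflection, and we continue $Y$ by
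\[
Y'=-3Y'(x',-x_n)+4Y'(x',-2x_n),\qquad Y_n=3Y_n(x',-x_n)-2Y_n(x',-2x_n).
\]
The resulting norms are uniform when $h$ stays in a compact subset of $(1,\infty)$, $k$ is fixed, and $q$ stays bounded in $C^\infty$.

\subsection{Normal modes}
On functions of mean zero define
\[
\CA=-\Delta_\Sp-(n-1),\qquad
\CM_hq=\text{the mean zero part of }\big(\rho_+\Phi_+[q]-\rho_-\Phi_-[q]\big)\big|_{\p B}.
\]
The operator $\CA$ is the linearization of $\kappa$. It is nonnegative, and its kernel is spanned by $\nu_1,\dots,\nu_n$. The operator $\CM_h$ is symmetric and positive, since $\langle\CM_hq,q\rangle=\int\rho|\nabla\Phi[q]|^2$. The linearized equation for the radial displacement $\eta$ is $\CM_h\eta_{tt}+\CA\eta=0$.

\begin{lemma}\label{L:modes}
There is a countable family of modes $(\mu(h),q(h))$, with $\mu\ge0$ and $q$ real of mean zero, such that
\[
\CA q=\mu^2\CM_hq .
\]
The maps $\mu$, $q$ and $\CM_hq$ are smooth in $h\in(1,\infty)$, the last two with values in every $H^s(\Sp)$. Moreover:

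a) For each mode, either $\mu\equiv0$, or $\mu>0$ and $\langle\CM_hq,\nu_i\rangle=0$ for all $h$ and $i$.

b) Suppose that $\eta,w\in L^2(\Sp)$ have mean zero, and that for some $h$ we have $\mu\langle\CM_hq,\eta\rangle=\langle\CM_hq,w\rangle=0$ for all modes. Then $\CA\eta=0$ and $w=0$.
\end{lemma}

\begin{proof}
Write $\Phi_-[q]$ as a single layer potential on $\p B$ and its mirror image. The integral equation for the density is uniquely solvable, and $h$ enters only through a smooth kernel that is analytic in $h$. Hence $\CM_h=\CM_\infty+R_h$, where $R_h$ is smoothing and analytic in $h$, and $\CM_\infty$ multiplies harmonics of degree $\ell$ by $\rho_+/\ell+\rho_-/(\ell+n-2)$. Being positive, $\CM_h$ is an isomorphism from $H^s$ to $H^{s+1}$ on functions of mean zero.

Consider $L_h=\CA^{1/2}\CM_h^{-1}\CA^{1/2}$ on the closed span in $L^2$ of the harmonics of degree at least two, with domain $H^3$. It is real, positive and self-adjoint, and it has compact resolvent. It differs from $L_\infty$ by a smoothing operator that is analytic in $h$. Rellich's theorem \cite[Theorem VII.3.9]{Ka} states that a self-adjoint analytic family with fixed domain and compact resolvent has a complete orthonormal system of eigenvectors which, with their eigenvalues, are analytic on the whole interval. Take the real and imaginary parts $f(h)$ of these eigenvectors, with eigenvalues $\mu(h)^2>0$. Iterating $f=\mu^2L_h^{-1}f$ shows that $f$ is smooth in $h$ with values in every $H^s$. Set $q=\CM_h^{-1}\CA^{1/2}f$, and add the modes $(0,\nu_i)$. This gives the equation and a).

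The functions $f$ span a core for $L_h$, so the functions $\CM_hq=\CA^{1/2}f$ span a dense subspace of the harmonics of degree at least two. Thus $\eta$ and $w$ in b) have degree one. The modes $(0,\nu_i)$ then give $\langle\CM_hw,w\rangle=0$, so $w=0$.
\end{proof}

\section{Main Results}

\noindent{\bf Definitions and statements of the theorems.} The height of the centroid and the virtual mass of a ball are
\[
y(t)=\frac1{|B|}\int_{\Omega_t}x_n\,dx>0,\qquad m=\Big(\rho_++\frac{\rho_-}{n-1}\Big)|B| .
\]
The following estimate makes no assumption on the shape of the drop or on its distance from $\Sigma$.

\begin{proposition}\label{P:mass}
There are $\ep_0,C>0$, depending only on $n$ and $\rho_\pm$, such that every two-drop solution with $E\le\ep_0$ satisfies
\[
|J+my'|\le C\big(E+W^{1/2}\big).
\]
\end{proposition}

\begin{theorem}\label{T:one}
There are $\ep_0,C_0>0$, depending only on $n$ and $\rho_\pm$, with the following property. If a two-drop solution on $[0,T)$ has $E\le\ep_0$ and $J(0)>C_0E$, then
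\[
T\le\frac{\big(\sqrt{m\,y(0)}+C_0\big)^2}{J(0)-C_0E}.
\]
\end{theorem}

For example, let $\Omega_0$ be the unit ball centered at $he_n$, $h>1$, and let $v^\perp=-UN_n$ with $U>0$. Then $2E=UJ(0)$. Also $2E\ge mU^2$ by Kelvin's minimum energy principle, because the outer flow extended by zero below $\Sigma$ competes with the flow past a ball in $\RR^n$. So for all small $U$,
\[
T\le\frac{(\sqrt h+C_0/\sqrt m)^2}{U(1-C_0U/2)} .
\]

\begin{theorem}\label{T:two}
For every $h>1$ and $L>0$ there are $\ep_1,c_1,C_1>0$ with the following property. Suppose that a two-drop solution on $[0,T)$ has $S_0=\{he_n+(1+\eta(\nu))\nu:\nu\in\Sp\}$ and
\begin{equation}\label{E:data}
|\eta|_{C^2(\Sp)}+|v^\perp(0)|_{C^1(S_0)}\le L\sqrt E,\qquad 0<E\le\ep_1 .
\end{equation}
If $J(0)\ge-c_1\sqrt E$, then $T\le C_1/\sqrt E$.
\end{theorem}

Time reversal changes the sign of $J$. Hence no solution satisfying \eqref{E:data} exists for all $t\in\RR$, and if $v(0)=0$ the lifespan is finite in both directions. Condition \eqref{E:data} holds, for some $L$ and all small $\ep$, along every smooth family $\eta=\ep\eta_0+O(\ep^2)$, $v^\perp=\ep w_0+O(\ep^2)$ for which $\CA\eta_0\ne0$ or $w_0\ne0$. The only directions left out are translations of the equilibrium.

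The theorems do not rely on an existence theory. To interpret them we use the local theory of \cite{SZ08,SZ11} in the following form. For a large integer $l$, an interface in $H^{\frac32l+1}$ and a velocity in $H^{\frac32l}$ generate a unique solution. Its time of existence is uniform for data that are bounded in these norms and whose interfaces lie in a small $H^{\frac32l-\frac12}$ neighborhood of a fixed embedded hypersurface.

\begin{coro}
For smooth data as in Theorem \ref{T:one} or Theorem \ref{T:two}, this solution has a finite lifespan $T^*$, and
\[
\limsup_{t\to T^*}\Big(|\Pi|_{L^\infty}+|Dv|_{L^\infty}+|\kappa|_{H^{\frac32l-1}}+|v|_{H^{\frac32l}}\Big)=\infty .
\]
Here $\Pi$ is the second fundamental form, and the norms of $v$ are taken off the interface.
\end{coro}

The proofs rest on four lemmas. They concern a fixed time, which we omit. Their constants depend only on $n$ and on the norms of the test objects in $\CV$ and $\CG$.

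\begin{defi}
The excess of $\Omega$ relative to a center $z$ is
\[
\beta=\beta(\Omega,z)=\frac12\int_S|N-\nu|^2\,dS .
\]
\end{defi}

Fusco and Julin \cite[Theorem 1.1]{FJ14} proved that, whenever $|\Omega|=|B|$, there is a center $z$ with
\begin{equation}\label{E:FJ}
\beta(\Omega,z)\le C(n)\big(|S|-|\Sp|\big).
\end{equation}
For a two-drop solution the right side is at most $C(n)E$.

\begin{lemma}\label{L:geom}
If $\beta\le\frac12$, then
\begin{gather}
\int_S\big(|N-\nu|^2+d^2\big)\,dS+\int_{\Omega\triangle B}d\,dx\le C\beta,\qquad |\Omega\triangle B|\le C\sqrt\beta,\label{E:geom}\\
\beta(\Omega,\tilde z)\le C\big(\beta+|\tilde z-z|^2\big)\quad\text{for all }\tilde z.\label{E:shift}
\end{gather}
\end{lemma}

\begin{proof}
Since $\dv\nu=(n-1)/r$ and $|\Omega|=|B|$, we have, as in \cite{FJ14},
\[
\beta=\int_S(1-\nu\cdot N)\,dS=|S|-|\Sp|+(n-1)\int_{\Omega\triangle B}\Big|1-\frac1r\Big|\,dx .
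\]
Both $d$ and $|\dv(d^2\nu)|$ are at most $C|1-1/r|$. Moreover
\[
\int_Sd^2\,dS\le\beta+\int_Sd^2\,\nu\cdot N\,dS=\beta+\int(\one_\Omega-\one_B)\dv(d^2\nu)\,dx .
\]
This gives the first bound in \eqref{E:geom}. The second follows by treating $\{d\le\sqrt\beta\}$ and its complement separately. For \eqref{E:shift}, note that $\nu$ changes by at most $4|\tilde z-z|$ where $r\ge\frac12$. Also $|S|\le|\Sp|+1$ and $|S\cap B_{1/2}|\le C\beta$.
\end{proof}

Fix $\beta_0>0$ so small that $\beta\le\beta_0$ implies $z_n\ge\frac12$ and, if $n=2$, also $S\subset B_2$. The first is possible because $\Omega\subset\RR^n_+$. The second is possible because $S$ is then a connected curve whose part outside $B_{3/2}$ has length $O(\beta)$. In the next three lemmas we assume $\beta\le\beta_0$.

If $Y\in\CV$ is tangent to $\p B$, then $|Y\cdot N|\le C(|N-\nu|+d)$, and so
\begin{equation}\label{E:tangent}
\int_S|Y\cdot N|^2\,dS\le C\beta .
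\end{equation}
We would like to combine this with a trace inequality for the potentials. No uniform trace inequality holds, since a potential can be very large in a nearly closed cavity. The remedy is to truncate at a height that depends on $\beta$.

\begin{lemma}\label{L:local}
Let $\mathcal U$ be $\Omega$ or $\RR^n\sm\overline\Omega$, and let $f\in H^1_{loc}(\overline{\mathcal U})$. If $Y\in\CV$ is supported in $B_3$ and tangent to $\p B$, then
\[
\Big|\int_{\mathcal U}\nabla f\cdot Y\,dx\Big|\le C\sqrt\beta\,|\nabla f|_{L^2(\mathcal U\cap B_4)} .
\]
\end{lemma}

\begin{proof}
Let $\Lambda_f=|\nabla f|_{L^2(\mathcal U\cap B_4)}$. We may assume that $\beta$ and $\Lambda_f$ are positive, and we set $\lambda=\Lambda_f/\sqrt\beta$. If $\mathcal U=\Omega$, put $s=-1$ and $K=B_{1/2}$. Otherwise put $s=1$ and $K=B_4\sm\overline B_2$. In both cases $-sN$ is the outer normal of $\mathcal U$, and $|S\cap K|\le C\beta$.

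Subtract a constant so that $0$ is a median of $f$ on $\mathcal U\cap K$. Let $F=\max(-\lambda,\min(\lambda,f))$. Each of the functions $\max(\pm F,0)^2\,\one_{\mathcal U}$ belongs to $BV(K)$ and vanishes on at least half of $K$. The Poincar\'e inequality in $BV(K)$ gives
\[
\int_{\mathcal U\cap K}F^2\,dx\le C\int_{\mathcal U\cap K}|F||\nabla F|\,dx+C\lambda^2|S\cap K| .
\]
Since $\lambda^2\beta=\Lambda_f^2$, it follows that $\int_{\mathcal U\cap K}F^2\le C\Lambda_f^2$.

Next let $\xi=\zeta(r)\nu$, where $\zeta=0$ for $r\ge4$ and $\zeta$ is defined on $[0,4]$ as follows. If $s=1$, take $\zeta=\min(r,4-r)$. If $s=-1$, take $\zeta=\frac13(4-r)r^{1-n}$ on $[\frac12,4]$, and let $\zeta$ be proportional to $r$ on $[0,\frac12]$. Then $\xi$ is Lipschitz and $s\dv\xi\ge c>0$ on $B_4\sm K$. Because $\zeta(1)=1$,
\[
\xi\cdot N\ge\tfrac12-C\big(|N-\nu|^2+d^2\big)\quad\text{on }S .
\]
The divergence theorem gives
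\[
\int_SF^2\,\xi\cdot N\,dS+s\int_{\mathcal U}F^2\dv\xi\,dx=-2s\int_{\mathcal U}F\,\xi\cdot\nabla F\,dx .
\]
Using \eqref{E:geom}, $|F|\le\lambda$ and the bound on $K$, and absorbing the right side, we obtain
\[
\int_{S\cap B_4}F^2\,dS+\int_{\mathcal U\cap B_4}F^2\,dx\le C\Lambda_f^2 .
\]
In particular, $\{|f|>\lambda\}\cap\mathcal U\cap B_4$ has volume at most $C\beta$. Finally,
\[
\int_{\mathcal U}\nabla f\cdot Y\,dx=-s\int_SF\,Y\cdot N\,dS+\int_{\mathcal U\cap\{|f|>\lambda\}}\nabla f\cdot Y\,dx .
\]
Both terms are at most $C\sqrt\beta\Lambda_f$ by Cauchy--Schwarz and \eqref{E:tangent}.
\end{proof}

From now on let $\Lambda=|v|_{L^2(\RR^n_+)}+W^{1/2}$.

\begin{lemma}\label{L:global}
If $Y\in\CV$ is tangent to $\p B$ and $g\in\CG$ is constant on $\p B$, then
\[
\Big|\int_S\phi_\pm\,Y\cdot N\,dS\Big|+\Big|\int_\Omega v\cdot\nabla g\,dx\Big|\le C\sqrt\beta\,\Lambda .
\]
\end{lemma}

\begin{proof}
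Let $\chi$ be a smooth cutoff that equals $1$ on $B_2$ and is supported in $B_3$. We assume that $\beta$ and $\Lambda$ are positive, since otherwise the integrals vanish.

\smallskip\noindent{\it The term with $g$.} We may take $g=0$ on $\p B$. The contribution of $(1-\chi)g$ is at most $C|v|_{L^2}|\Omega\sm B_2|^{1/2}\le C\sqrt\beta\Lambda$. So we may replace $g$ by $\chi g$.

The field $v$ is divergence free in all of $\RR^n$ in the sense of distributions. Hence $v_i=\sum_j\p_j\Psi_{ij}$, where $\Psi_{ij}=\Delta^{-1}(\p_jv_i-\p_iv_j)$ is antisymmetric and $|\nabla\Psi|_{L^2}\le C|v|_{L^2}$. It follows that
\[
v\cdot\nabla g=\sum_{i<j}\nabla\Psi_{ij}\cdot(\p_ig\,e_j-\p_jg\,e_i).
\]
The fields in parentheses are divergence free. They are tangent to $\p B$ because $\nabla g$ is normal to it. Lemma \ref{L:local} with $\mathcal U=\Omega$ gives the bound.

\smallskip\noindent{\it Splitting $Y$.} In coordinates centered at $z$, the antisymmetric matrix
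\[
\Theta_{ij}(x)=\int_0^1\sigma^{n-2}\big(x_jY_i(\sigma x)-x_iY_j(\sigma x)\big)\,d\sigma
\]
satisfies $\sum_j\p_j\Theta_{ij}=Y_i$. Let $Y^0$ have components $\sum_j\p_j(\chi\Theta_{ij})$, and let $Y^1=Y-Y^0$. Both fields lie in $\CV$, with norms controlled by that of $Y$. The field $Y^0$ is supported in $B_3$ and tangent to $\p B$, and $Y^1$ vanishes on $B_2$.

For $\phi_+$, apply Lemma \ref{L:local} to $Y^0$, and bound $\int_\Omega v\cdot Y^1$ by $C|v|_{L^2}|\Omega\sm B_2|^{1/2}$.

For $\phi_-$, define $f=\phi_-$ in $\overline D$ and $f(x)=\phi_-(x',0)$ for $x_n<0$. Then
\[
\int_{\{x_n>-4\}\sm\Omega}|\nabla f|^2\,dx\le4\Lambda^2 ,
\]
and $B_4\subset\{x_n>-4\}$. So Lemma \ref{L:local} applies to $Y^0$. If $n=2$, then $Y^1=0$ on $S$ and the proof is complete.

\smallskip\noindent{\it The far part when $n\ge3$.} Let $\mathcal O=\{x_n>-4\}\sm\overline B_2$. A function $u\in BV(\mathcal O)$ can be extended into $B_2$ from $B_3\sm B_2$, and across $\{x_n=-4\}$ by reflection, with controlled total variation. Hence $|u|_{L^{n/(n-1)}}\le C|Du|(\mathcal O)$, with $C$ independent of $z$.

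Put $\lambda=\Lambda/\sqrt\beta$ and $F=\max(-\lambda,\min(\lambda,f))$. Apply this inequality to $u=|F|^\alpha\one_{\mathcal O\sm\Omega}$, where $\alpha=\frac{2(n-1)}{n-2}>2$. The norm $\|F\|$ of $F$ in $L^{2n/(n-2)}(\mathcal O\sm\Omega)$ is finite by the decay of $\phi_-$. Since $|S\sm B_2|\le C\beta$, we get
\[
\|F\|^\alpha\le C\|F\|^{\alpha-1}\Lambda+C\lambda^\alpha\beta .
\]
Thus $\|F\|\le C(\Lambda+\lambda\beta^{1/\alpha})\le C\lambda\beta^{1/\alpha}$, and
\[
\big|\{|f|>\lambda\}\cap(\mathcal O\sm\Omega)\big|\le C\beta^{n/(n-1)}\le C\beta .
\]
The slab $\{-4<x_n<-2\}$ lies in $\mathcal O\sm\Omega$, and $f$ is independent of $x_n$ there. So $\{|f|>\lambda\}\cap\Sigma$ has area at most $C\beta$. The function $f-F$ has bounded support in $\overline D$. The Sobolev inequality for $W^{1,1}(\Sigma)$ and H\"older's inequality give
\[
\int_\Sigma|f-F|\,dx'\le C\beta^{\frac1{n-1}}\int_{\Sigma\cap\{|f|>\lambda\}}|v|\,dx'\le C\sqrt\beta\,W^{1/2}.
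\]
By the divergence theorem in $D$,
\[
\int_S\phi_-Y^1\cdot N\,dS=\int_SF\,Y^1\cdot N\,dS-\int_{D\cap\{|f|>\lambda\}}v\cdot Y^1\,dx-\int_\Sigma(f-F)Y^1_n\,dx' .
\]
The first term is at most $C\lambda|S\sm B_2|\le C\sqrt\beta\Lambda$. The other two are at most $C\sqrt\beta\Lambda$ by the preceding bounds.
\end{proof}

The last lemma is Green's reciprocity between the actual flow and a flow around the ball.

\begin{lemma}\label{L:green}
Let $(\Phi,Y)$ be an interior or an exterior pair. Let $X\in\CV$ and $g\in\CG$ be such that $X\cdot\nu=Y\cdot\nu$ on $\p B$ and $g-\Phi$ is constant on $\p B$. Then, in the two cases respectively,
\begin{align}
\int_S\phi_+X\cdot N\,dS&=\int_\Omega v\cdot\nabla g\,dx+O(\sqrt\beta\Lambda),\label{E:gin}\\
\int_S\phi_-X\cdot N\,dS&=\int_\Omega v\cdot\nabla g\,dx-\int_\Sigma\phi_-\p_n\Phi\,dx'+O(\sqrt\beta\Lambda).\label{E:gout}
\end{align}
\end{lemma}

\begin{proof}
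By Lemma \ref{L:global} we may take $X=Y$ and $g=\Phi$. The divergence theorem gives
\[
\int_S\phi_+Y\cdot N=\int_\Omega v\cdot Y,\qquad
\int_S\phi_-Y\cdot N=-\int_Dv\cdot Y-\int_\Sigma\phi_-\p_n\Phi .
\]
On the relevant region, $\Omega$ or $D$, the field $Y-\nabla\Phi$ is $O(d)$ and vanishes outside $\Omega\triangle B$. By \eqref{E:geom}, replacing $Y$ by $\nabla\Phi$ in the volume integrals costs $O(\sqrt\beta\Lambda)$. This proves \eqref{E:gin}. For \eqref{E:gout}, use in addition $\int_{\RR^n_+}v\cdot\nabla\Phi=0$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{P:mass}.} Fix a time and choose $z$ by \eqref{E:FJ}. Then $\beta\le CE\le\beta_0$ if $\ep_0$ is small. For $r\ge\frac12$ let
\[
\Phi=-\frac{x_n-z_n}{(n-1)r^n},\qquad Y=\nabla\Phi ,
\]
and extend $\Phi$ and $Y$ into $B_{1/2}$ as in Section 3. Since $z_n\ge\frac12$, this is an exterior pair, and its norms do not depend on $z$. On $\p B$ we have $Y\cdot\nu=\nu_n$ and $\Phi=-(x_n-z_n)/(n-1)$. So \eqref{E:gout} applies with $X=e_n$ and $g=-x_n/(n-1)$. Also $\int_S\phi_+N_n=\int_\Omega v_n=|B|y'$. Therefore
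\[
J=-my'-\rho_-\int_\Sigma\phi_-\p_n\Phi\,dx'+O(\sqrt\beta\Lambda).
\]
On $\Sigma$, the function $(n-1)\p_n\Phi$ is the divergence in $x'$ of $(x'-z')/r^n$. The norm of this field in $L^2(\Sigma)$ is $Cz_n^{(1-n)/2}\le C$. Integration by parts bounds the integral over $\Sigma$ by $CW^{1/2}$. Finally, $\sqrt\beta\Lambda\le C(E+W^{1/2})$. \hfill$\square$

\medskip
\noindent{\bf Proof of Theorem \ref{T:one}.} By Proposition \ref{P:mass} and \eqref{E:J}, we can choose $C_0$ so that $Q=J-C_0E$ satisfies
\[
my'\le-Q+C_0\sqrt{Q'} .
\]
The function $Q$ is nondecreasing and $Q(0)>0$. Let $0<\vartheta<1$ and $\sigma=C_0^2/(4\vartheta)$. Then
\[
my'\le-(1-\vartheta)Q+\sigma Q'/Q .
\]
Let $u(t)=\int_0^tQ$. Integrating and using $y>0$, we find $(1-\vartheta)u\le my(0)+\sigma\log(Q/Q(0))$. Together with $Q\ge Q(0)$, this gives
\[
u'\ge Q(0)\exp\Big(\frac{\max\big((1-\vartheta)u-my(0),\,0\big)}{\sigma}\Big).
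\]
Separation of variables yields $TQ(0)\le(my(0)+\sigma)/(1-\vartheta)$. With the choice $2\vartheta=C_0/(\sqrt{my(0)}+C_0)$, the right side is at most $(\sqrt{my(0)}+C_0)^2$. \hfill$\square$

\medskip
\noindent{\bf Proof of Theorem \ref{T:two}.} Put $\ep=\sqrt E$. We will show that $J$ increases by a fixed multiple of $\ep$ within time $O(1/\ep)$, and then apply Theorem \ref{T:one}. Constants may now depend on $h$, on $L$ and on the mode under consideration.

Fix a mode from Lemma \ref{L:modes} and a compact interval $I\subset(1,\infty)$ containing $h$ in its interior. For a center $z$ with $z_n\in I$, evaluate $\mu$, $q$ and $\CM$ at the height $z_n$. Let $\chi(r)$ be a smooth cutoff with $\chi(1)=1$, and set
\[
g_z=\chi(r)\,(\CM q)(\nu),\qquad
X_z=\chi(r)q(\nu)\,\nu-r^{2-n}(r^{n-1}\chi)'\,(\nabla_\Sp\Delta_\Sp^{-1}q)(\nu).
\]
We take $\chi$ supported so close to $1$ that both are smooth and compactly supported in $\RR^n_+$. They depend smoothly on $z$. The field $X_z$ is divergence free, and $X_z\cdot\nu=q$ on $\p B$. Define
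\[
a=\int(\one_{\Omega_t}-\one_B)\,g_z\,dx,\qquad b=P_{X_z}=\int\rho v\cdot X_z\,dx,\qquad Z_z=b+i\mu a .
\]
For fixed $z$ we have $a'=\int_{\Omega_t}v\cdot\nabla g_z$.

\medskip
\noindent{\bf I.} \emph{At times when $\beta(\Omega_t,z)\le C\ep^2$,}
\begin{equation}\label{E:osc}
|a'-b|\le C(\ep^2+W),\qquad |b'+\mu^2a|\le C\ep^2 .
\end{equation}

Apply Lemma \ref{L:green} to the pairs that extend $\Phi_\pm[q]$, with $X=X_z$. The integral over $\Sigma$ vanishes, so
\[
b=\int_\Omega v\cdot\nabla(\rho_+\Phi_+-\rho_-\Phi_-)\,dx+O(\sqrt\beta\Lambda).
\]
By Lemma \ref{L:global} we may replace $\rho_+\Phi_+-\rho_-\Phi_-$ by $g_z$. Since $\sqrt\beta\Lambda\le C(\ep^2+W)$, the first bound follows.

For the second, \eqref{E:PX} gives $b'=-\int_S\dv_SX_z+O(\ep^2)$. Let $\mathsf S$ be the symmetric part of $DX_z$, and let $\Xi=2\mathsf S\nu-(\nu\cdot\mathsf S\nu)\nu$. Then
\[
-\dv_SX_z=N\cdot\mathsf SN=\Xi\cdot N+(N-\nu)\cdot\mathsf S(N-\nu)-(\nu\cdot\mathsf S\nu)(1-\nu\cdot N).
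\]
On the sphere the last two terms vanish, and $\int_{\p B}\dv_SX_z=(n-1)\int_\Sp q=0$. So for every bounded $C^2$ domain $\Omega$, of any volume,
\begin{equation}\label{E:var}
\int_S\dv_SX_z\,dS=-\int(\one_\Omega-\one_B)\dv\Xi\,dx+O\Big(\int_S|N-\nu|^2\,dS\Big).
\end{equation}
To identify $\dv\Xi$, take $\Omega=\{r<1+\sigma f(\nu)\}$ with $f$ smooth and $\sigma\to0$. The left side of \eqref{E:var} equals $\int_S(\kappa-n+1)X_z\cdot N=\sigma\langle\CA q,f\rangle+O(\sigma^2)$. The right side equals $-\sigma\langle\dv\Xi,f\rangle+O(\sigma^2)$. Hence $-\dv\Xi=\CA q=\mu^2g_z$ on $\p B$, and so $|\dv\Xi+\mu^2g_z|\le Cd$ everywhere. Now \eqref{E:var} and \eqref{E:geom} give $\int_S\dv_SX_z=\mu^2a+O(\beta)$, which proves {\bf I}.

\medskip
\noindent{\bf II.} \emph{Let $z^0=he_n$. There are $\theta>0$ and a finite set of modes, depending only on $h$, $L$, $n$ and $\rho_\pm$, such that for small $\ep$ all data obeying \eqref{E:data} have $|Z_{z^0}(0)|\ge\theta\ep$ for one of these modes.}

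Note first that $\beta(\Omega_0,z^0)\le C\ep^2$ by \eqref{E:data}. Also $W(0)\le C\ep^2$ by the mean value inequality, because $v(0)$ is harmonic in a fixed slab around $\Sigma$.

If {\bf II} fails, there is a sequence of data with $\ep\to0$ along which $Z_{z^0}(0)/\ep\to0$ for every mode. Along a subsequence, $\eta/\ep\to\eta_0$ in $C^1(\Sp)$, and $v^\perp/\ep\to w_0$ uniformly when viewed on $\Sp$. Both limits have mean zero. We have $a(0)/\ep\to\langle\CM_hq,\eta_0\rangle$. By \eqref{E:osc},
\[
b(0)/\ep=\ep^{-1}\int_{S_0}g_{z^0}\,v^\perp\,dS+O(\ep)\to\langle\CM_hq,w_0\rangle .
\]
Lemma \ref{L:modes} b) gives $\CA\eta_0=0$ and $w_0=0$.

The surfaces $S_0$ are uniformly $C^1$ close to the sphere, so the kinetic energy is at most $C|v^\perp|^2_{L^\infty}=o(\ep^2)$. Expanding the area under the volume constraint gives
\[
|S_0|-|\Sp|=\tfrac12\ep^2\int_\Sp\big(|\nabla\eta_0|^2-(n-1)\eta_0^2\big)\,dS+o(\ep^2)=o(\ep^2).
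\]
This contradicts $E=\ep^2$, and {\bf II} follows. From here on we fix a mode with $|Z_{z^0}(0)|\ge\theta\ep$.

\medskip
\noindent{\bf III.} \emph{After shrinking $I$ around $h$, at times when $\beta(\Omega_t,z)\le C\ep^2$,}
\begin{equation}\label{E:obs}
|a'|\le\tfrac18\theta\ep+C\big(W^{1/2}+\ep^2\big).
\end{equation}

Let $\delta>0$. By Lemma \ref{L:dense} there is a function $k$ such that, at the height $h$, the difference $\CM q-\Phi^k|_{\p B}$ has norm less than $\delta$ in $H^{1/2}(\Sp)$ modulo constants. By continuity this persists for $z_n\in I$ if $I$ is small. Extend the mean zero part of this difference, by a fixed linear extension operator, to a smooth compactly supported function $G$ with $|\nabla G|_{L^2}\le C(n)\delta$. Apply \eqref{E:gout} to the pair that extends $\Phi^k$, with $X=0$ and $g=g_z-G$. This gives
\[
a'=\int_\Omega v\cdot\nabla G\,dx+\int_\Sigma\phi_-\,k(x'-z')\,dx'+O(\sqrt\beta\Lambda).
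\]
The first term is at most $C(n,\rho_\pm)\delta\ep$, and we choose $\delta$ to make it at most $\theta\ep/8$. The second is at most $CW^{1/2}$ by Poincar\'e's inequality, since $k$ has mean zero. The last is at most $C(\ep^2+W^{1/2})$. This proves {\bf III}.

\medskip
\noindent{\it Following the center.} If $\mu\equiv0$, let $\tau=1$. Otherwise $\mu$ is bounded below on $I$, and the mean of $|\cos|$ is $2/\pi>\frac12$. So in both cases we can fix $\tau$ such that
\begin{equation}\label{E:mean}
\int_0^\tau\big|\mathrm{Re}\,(e^{i\mu t}Z)\big|\,dt\ge\frac\tau2|Z|
\end{equation}
for all heights in $I$ and all $Z\in\mathbb C$, with $Z$ real when $\mu\equiv0$.

Let $t_j=j\tau$. For $t>0$ choose a center $z(t)$ by \eqref{E:FJ}, and put $z^j=z(t_j)$ for $j\ge1$. We claim that for $t_j<t\le t_{j+1}$,
\begin{equation}\label{E:center}
|z(t)-z^j|\le C\ep,\qquad \beta(\Omega_t,z^j)\le C\ep^2 .
\end{equation}
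To see this, let $e$ be a unit vector in the direction of $z(t)-z^j$, and let $f$ be $e\cdot(x-z^j)$ truncated to $[-2,2]$. The time derivative of $\int_{\Omega_t}f$ is $\int_{\Omega_t}v\cdot\nabla f=O(\ep)$. By \eqref{E:geom}, the integrals of $f$ over the unit balls centered at $z(t)$ and $z^j$ differ by $O(\ep)$. This difference is at least $|B|\min(|z(t)-z^j|,1)$. The first bound in \eqref{E:center} follows, and \eqref{E:shift} gives the second.

Let $M=\lfloor\gamma/\ep\rfloor$, with $\gamma>0$ a small constant. We may assume $T>t_M$, since otherwise the theorem holds. By \eqref{E:center}, $|z^j-z^0|\le C\gamma$ for $j\le M$. So all the heights $z^j_n$ lie in $I$ if $\gamma$ is small.

Changing the center alters $Z$ only to second order:
\begin{equation}\label{E:jump}
|Z_{z^{j+1}}(t_{j+1})-Z_{z^j}(t_{j+1})|\le C\ep^2 .
\end{equation}
Indeed, $X_z$ changes by $O(\ep)$ in $L^2$, so $b$ changes by $O(\ep^2)$. This suffices when $\mu\equiv0$. When $\mu>0$, the change in $\mu$ and the size of $a$ are both $O(\ep)$. With $B^j$ the unit ball centered at $z^j$, the change in $a$ is
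\[
\int(\one_\Omega-\one_{B^{j+1}})(g_{z^{j+1}}-g_{z^j})\,dx+\int(\one_{B^j}-\one_{B^{j+1}})\,g_{z^j}\,dx .
\]
The first integral is $O(\ep^2)$ by \eqref{E:geom}. The second is $(z^j-z^{j+1})\cdot\langle\CM q,\nu\rangle+O(\ep^2)$, and its leading term vanishes by Lemma \ref{L:modes} a). This proves \eqref{E:jump}.

\medskip
\noindent{\it Growth of the impulse.} For $j<M$ let
\[
A_j=|Z_{z^j}(t_j)|,\qquad W_j=\int_{t_j}^{t_{j+1}}W\,dt .
\]
By \eqref{E:osc} and \eqref{E:center}, on $[t_j,t_{j+1}]$ we have
\[
\big|Z_{z^j}(t)-e^{i\mu(t-t_j)}Z_{z^j}(t_j)\big|\le C(\ep^2+W_j).
\]
With \eqref{E:jump} this gives
\begin{equation}\label{E:step1}
A_{j+1}\ge A_j-C(\ep^2+W_j).
\end{equation}
Since $b=\mathrm{Re}\,Z$, it also gives, together with \eqref{E:mean}, \eqref{E:osc} and \eqref{E:obs},
\[
\frac\tau2A_j\le\int_{t_j}^{t_{j+1}}|a'|\,dt+C(\ep^2+W_j)\le\frac{\tau\theta}8\,\ep+C\big(W_j^{1/2}+W_j+\ep^2\big).
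\]
Hence there is $c>0$, independent of $\gamma$, such that for small $\ep$,
\begin{equation}\label{E:step2}
A_j\ge\tfrac12\theta\ep\quad\Longrightarrow\quad W_j\ge c\ep^2 .
\end{equation}

Suppose that $\sum_{j<M}W_j\le\gamma\ep$. Summing \eqref{E:step1} gives $A_j\ge\theta\ep-2C\gamma\ep$ for all $j<M$. We fix $\gamma$ so small that this is at least $\frac12\theta\ep$. Then \eqref{E:step2} gives $\sum_{j<M}W_j\ge cM\ep^2\ge\frac12c\gamma\ep$. So in every case $\sum_{j<M}W_j\ge\min(1,c/2)\gamma\ep$. By \eqref{E:J} there is a constant $c_1>0$ with
\[
J(t_M)\ge J(0)+3c_1\ep .
\]
Only finitely many modes occur in {\bf II}, so $c_1$ and all other constants can be chosen to depend only on $h$, $L$, $n$ and $\rho_\pm$.

If $J(0)\ge-c_1\ep$ and $\ep$ is small, then $J(t_M)-C_0E\ge c_1\ep$. Also $y(t_M)\le C$, because $|y'|\le C\ep$ and $t_M\le\gamma\tau/\ep$. Theorem \ref{T:one}, applied from time $t_M$, gives $T\le t_M+C/\ep\le C_1/\ep$. \hfill$\square$

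\medskip
\noindent{\bf Proof of the corollary.} The theorems give $T^*<\infty$. Suppose that the four norms stay bounded on $[0,T^*)$. Then the flow maps of the two fluids and their inverses have derivatives bounded by some constant $A$. We first show that the interface cannot approach itself; compare \cite{FIL16,CS16,Co19}.

There are $c,C>0$ such that two points of $\p\Omega_0^+$ at distance $\ell\le c$ are joined in $\p\Omega_0^+$ by a curve of length at most $C\ell$. Let $x,\tilde x\in\p\Omega_t^+$ with $|x-\tilde x|\le c/A$. Each component of the segment $[x,\tilde x]\sm\p\Omega_t^+$ lies in one fluid. Pull it back by the flow of that fluid, join its endpoints within $\p\Omega_0^+$, and push this curve forward by the same flow. Doing so for every component produces a curve in $\p\Omega_t^+$ from $x$ to $\tilde x$ of length at most $CA^2|x-\tilde x|$.

Since $\Pi$ is bounded, the interface is therefore a single graph, with uniform $C^2$ bounds, in a ball of fixed radius about each of its points. Elliptic regularity and the bound on $\kappa$ make these graphs bounded in $H^{\frac32l+1}$. The interfaces also stay in a bounded region. So along a sequence $t_j\to T^*$ they converge in $H^{\frac32l-\frac12}$ to an embedded hypersurface. The local theory then continues the solution from $t_j$ for a time independent of $j$, which contradicts the definition of $T^*$. \hfill$\square$

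\bigskip
\noindent{\bf Notation}

\noindent $\Sigma$: the plane of symmetry.
\\ $\Omega_t$, $S_t$, $D_t$: the upper drop, its boundary, and the rest of $\RR^n_+$.
\\ $N$, $\kappa$, $\Pi$: the outer normal, mean curvature and second fundamental form.
\\ $E$: the energy above equilibrium, see \eqref{E:energy}.
\\ $P_X$: the momentum tested against $X$. The impulse toward $\Sigma$ is $J=P_{-e_n}$.
\\ $W=\int_\Sigma|v|^2dx'$ and $\Lambda=|v|_{L^2(\RR^n_+)}+W^{1/2}$.
\\ $y$, $m$: the height of the centroid and the virtual mass of a ball.
\\ $r$, $\nu$, $d$, $B$: the radius, radial direction, truncated distance to the unit sphere, and unit ball, relative to a center $z$.
\\ $\beta(\Omega,z)$: the excess of $\Omega$ relative to $z$.
\\ $\CV$, $\CG$: the classes of test fields and test functions.
\\ $\CA$, $\CM_h$: the linearized curvature and the mass operator at height $h$.

\end{document}
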